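\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{\sc Theorem}[section]
\newtheorem{lemma}[theorem]{\sc Lemma}
\newtheorem{definition}[theorem]{\sc Definition}
\newtheorem{remark}{\sc Remark}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathcal E}
\newcommand{\D}{\mathcal D}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\sym}{sym}
\newcommand{\step}[1]{\par\smallskip\noindent{\bf #1}}

\title[Finite-strain poroelasticity from fluid-structure interaction]
{Biot's finite-strain equations as the limit of the motion of a porous elastic solid in a viscous incompressible fluid}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Biot's equations are the standard model for a deformable porous solid saturated by a fluid. Their rigorous derivations start from a linearized problem in which the pores do not move.

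We derive the nonlinear, finite-strain Biot system from the full moving-interface problem, in which the three-dimensional Navier--Stokes equations are coupled to undamped quasilinear elastodynamics. The skeleton has period $\e$, and the strain and pressure range over a set which does not depend on $\e$. We prove that the pore-scale solution exists as long as the Biot solution is smooth and stays in this set, and that the deformation gradient, velocity and pressure differ from their two-scale limits by $O(\e)$ in the maximum norm. For loads below a threshold independent of $\e$, this holds uniformly up to time $\e^{-\beta}$, for every $\beta$. The main step is an energy inequality for the linearized free-boundary problem whose growth rate is independent of $\e$, although the fluid velocity gradient is of order $1/\e$.
\end{abstract}

\maketitle

\section{Introduction}

This paper studies an elastic solid pierced by a fine network of pores, together with the viscous incompressible fluid which fills them. We ask whether their coupled motion exists for a time that does not shrink with the size of the pores, and which equations describe it in the limit.

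For a fixed geometry, local existence was proved by Coutand and Shkoller, for the linear Kirchhoff law in \cite{CS1} and for quasilinear elasticity in \cite{CS2}. The regularity required of the data was lowered in \cite{KT,RV,BGT}. Global solutions near a flat interface were obtained in \cite{KO} with damping in the solid, and in \cite{Co} without it. The constants in these results depend on the geometry, so they give no information when the pores become small.

Porous solids are described in practice by the consolidation equations of Biot \cite{Bi1}, and by their finite-strain version \cite{Bi2} when the deformation changes the porosity and the permeability. The linear equations were obtained from the microstructure by two-scale expansions in \cite{Au,SP,BK}, and rigorously in \cite{Ng,CFGM,MW}. The starting point in these works is a linear system with a fixed interface, as it is in recent work on elastic inclusions \cite{CH}. With a moving interface, nonlinear effective equations were derived formally in \cite{BPE,CBHO}. Rigorous results for evolving pores assume that the evolution is prescribed \cite{WP}, or that the grains are balls whose radii change through a reaction \cite{GPPW,EH}. We refer to \cite{Du} for a discussion, in the setting of suspensions, of the difficulty of coupling homogenization with the dynamics of the microstructure. To our knowledge, the nonlinear Biot equations have not been derived rigorously from the problem of \cite{CS1,CS2}, and no lower bound on the lifespan uniform in the pore size is known in this regime.

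We now state the problem. Let $\T^3=\R^3/\mathbb Z^3$ be divided by a smooth closed surface $\Gamma_Y$ into two open sets $Y_s$ and $Y_f$, each with boundary $\Gamma_Y$. We assume that \emph{the periodic lifts of $Y_s$ and of $Y_f$ to $\R^3$ are both connected}. For $\e=1/n$, $n\in\mathbb N$, put
$$\Omega_s=\{x\in\T^3: x/\e\in Y_s\},\qquad \Omega_f=\{x\in\T^3: x/\e\in Y_f\},\qquad \Gamma=\partial\Omega_s ,$$
and let $N$ be the unit normal pointing out of the solid. The stored energy $W$ is smooth on $\{|F-I|<1\}$ and satisfies
\begin{equation}\label{W}
W'(I)=0,\qquad W''(I)G:G\ge c\,|\sym G|^2\quad\text{for all }G\in\R^{3\times3},
\end{equation}
with $c>0$. This includes the Kirchhoff and Saint Venant--Kirchhoff laws. The unknowns are the deformation $\eta$ of the skeleton and the Eulerian velocity $u^f$ and pressure $\e^{-2}p^f$ of the fluid. They solve
\begin{subequations}\label{fsi}
\begin{alignat}{2}
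\rho_s\eta_{tt}&=\e^{-2}\big(\dv W'(\nabla\eta)+f\big)&\quad&\text{in }\Omega_s,\\
\rho_f(u^f_t+u^f\cdot\nabla u^f)&=\dv T^f,\qquad \dv u^f=0&&\text{in }\T^3\setminus\eta(t,\overline{\Omega_s}),\\
T^f&=2\nu\sym\nabla u^f-\e^{-2}p^fI,\\
u^f\circ\eta&=\eta_t&&\text{on }\Gamma,\\
\e^{-2}W'(\nabla\eta)N&=(T^f\circ\eta)(\cof\nabla\eta)N&&\text{on }\Gamma .
\end{alignat}
\end{subequations}
The constants $\rho_s,\rho_f,\nu>0$ are fixed, and $f(t,x)$ is a smooth load with $\int_{\T^3}f\,dx=0$. This is the scaling of consolidation. A pressure of order $\e^{-2}$ is needed to drive the fluid through the pores at unit speed, and the stiffness and load are those for which this pressure produces strains that do not vanish with $\e$.

In this regime the interface moves by $O(1/\e)$ pore diameters, and the fluid crosses $O(1/\e)$ pores per unit time. Its velocity gradient is of order $1/\e$. The Lagrangian coordinates of \cite{CS1,CS2} therefore stay close to the identity only for a time of order $\e$, and a direct energy estimate gives a growth rate which blows up as $\e\to0$.

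The proof is organized as follows. In Section \ref{s:ale} we fix the domain by a map which follows the skeleton and not the fluid. The effective equations are defined in Section \ref{s:eff}, and the results are stated in Section \ref{s:main}. Sections \ref{s:adm}--\ref{s:est} treat the linearized problem. Two of its terms are singular: the variation of the pressure load on the moving walls, and the variation of the incompressibility constraint. The Piola identity turns the first into a term involving only the pressure gradient, which is bounded. It turns the second into the divergence of a bounded flux, which we absorb by correcting the test function inside the pores. The resulting growth rate is bounded independently of $\e$, and is integrable in time when the macroscopic motion comes to rest exponentially. All the other linear estimates may then lose powers of $\e$.

In Section \ref{s:app} we solve the Biot system and construct approximate solutions of arbitrary order. In Section \ref{s:it} we correct them by a Newton scheme with smoothing in time only. Sections \ref{s:proof} and \ref{s:uni} complete the proof.

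Several tools are borrowed. The penalization of the constraint and the use of tangential difference quotients follow \cite{CS1}. The two-scale ansatz is of the type used in \cite{BK,BPE,CBHO}. Compensating polynomial losses by the accuracy of an approximate solution is classical \cite{Gu}, and was combined with Nash--Moser iteration in \cite{TZ}.

\section{Formulation of the problem on a fixed domain}\label{s:ale}

For a field $\phi$, let $\E\phi\in H^1(\T^3)$ be the field which equals $\phi$ in $\Omega_s$ and is harmonic in $\Omega_f$. We extend the deformation to the pores by
\begin{equation}\label{gauge}
\eta-\Id=\E(\eta-\Id).
\end{equation}
As long as $|\nabla\eta-I|\le\frac12$, the map $\eta(t)$ is a bi-Lipschitz homeomorphism of $\T^3$ which sends $\Omega_f$ onto the fluid domain. Put
$$F=\nabla\eta,\qquad J=\det F,\qquad A=\cof F=JF^{-T},\qquad M(F)G=2\nu\sym(GF^{-1})A .$$
Let $v=\eta_t$ in $\Omega_s$, and let $v=u^f\circ\eta$ and $q=p^f\circ\eta$ in $\Omega_f$. The \emph{relative velocity} $z=v-\E v$ vanishes in $\overline{\Omega_s}$. Define
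$$(\varrho,P)=(\rho_s,\,W'(F))\ \text{ in }\Omega_s,\qquad (\varrho,P)=(\rho_fJ,\ \e^2M(F)\nabla v-qA)\ \text{ in }\Omega_f .$$
By the chain rule, \eqref{fsi} is equivalent to
\begin{subequations}\label{ale}
\begin{alignat}{2}
\eta_t&=\E v&&\text{in }\T^3,\label{ale.a}\\
\e^2\big(\varrho v_t+\rho_f\nabla v\,A^Tz\big)-\dv P-1_{\Omega_s}f&=0&\qquad&\text{in }\T^3,\label{ale.b}\\
A:\nabla v&=0&&\text{in }\Omega_f .\label{ale.c}
\end{alignat}
\end{subequations}
The two interface conditions are expressed by requiring that $v\in H^1(\T^3)$ and that \eqref{ale.b} hold in the sense of distributions.

\section{Notation and conventions}

We write $(\nabla\phi)_{ij}=\partial_j\phi_i$ and $G:H=G_{ij}H_{ij}$, and take divergences of matrices row by row. The norm and inner product of $L^2$ are $\|\cdot\|$ and $(\cdot,\cdot)$, with a subscript $s$ or $f$ when restricted to one phase. Elements of $H^1_0(\Omega_f)$ are extended by zero. The space $H^m_{\rm pw}$ consists of functions which are of class $H^m$ in each phase.

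For $0\le m\le3$, let
$$\mathcal H^m=\big(H^1(\T^3)\cap H^{m+1}_{\rm pw}\big)\times H^m(\Omega_f).$$
Let $\mathcal G^m$ be the Hilbert space of pairs $(\ell,g)$ with $g\in H^m(\Omega_f)$ and
\begin{equation}\label{ell}
\ell(\phi)=(h_0,\phi)+(H_0,\nabla\phi),\qquad h_0,H_0\in H^m_{\rm pw}.
\end{equation}
The norm of $\ell$ is that of its representative $(h_0,H_0)$ of least norm, which depends linearly on $\ell$. Surface forces in $H^{m+1/2}(\Gamma)$ have the form \eqref{ell}, by the divergence theorem.

A \emph{motion} is a triple $X=(\eta,v,q)$ which satisfies \eqref{gauge}, \eqref{ale.a} and $|F-I|\le\frac12$, and for which $\eta-\Id$ and $(v,q)$ are $C^\infty$ in time with values in $H^4_{\rm pw}$ and $\mathcal H^3$. We denote by $\Phi(X)$ the pair of left-hand sides of \eqref{ale.b} and \eqref{ale.c}. It takes values in $\mathcal G^3$. A \emph{solution} is a motion with $\Phi(X)=0$. It is a classical solution in each phase.

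The constants $c$ and $C$ never depend on $\e$. We write $C_\e$ for a quantity bounded by $C\e^{-\kappa}$. The exponent $\kappa$ may depend only on the number of derivatives involved and on the number $\beta$ in \eqref{length} below. After dilation by $1/\e$ the two phases are uniformly smooth. Hence the Sobolev, trace and product inequalities, and the regularity estimates for the Dirichlet Laplacian in $\Omega_f$, all hold with constants $C_\e$.

\section{The effective equations}\label{s:eff}

Given a macroscopic gradient $\mathsf F$ and a pressure $p\in\R$, the deformed cell is found by solving for a continuous periodic field $w(y)$ with $\int_{Y_s}w=0$. With $F=\mathsf F+\nabla_yw$, the problem is
\begin{equation}\label{cell1}
\dv_yW'(F)=0\ \text{ in }Y_s,\qquad (W'(F)+pA)N=0\ \text{ on }\Gamma_Y,\qquad \Delta_yw=0\ \text{ in }Y_f .
\end{equation}
The vector $AN$ involves only tangential derivatives, so it is the same on both sides of $\Gamma_Y$. The flow through the deformed cell under a pressure gradient $\zeta\in\R^3$ is the periodic solution $(z,\varpi)$, with $\int_{Y_f}\varpi=0$, of
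\begin{equation}\label{cell2}
\begin{gathered}
-\dv_y(M(F)\nabla_yz)+A(\zeta+\nabla_y\varpi)=0,\quad \dv_y(A^Tz)=0\quad\text{in }Y_f,\\
z=0\quad\text{in }\overline{Y_s}.
\end{gathered}
\end{equation}
The effective stress, porosity and permeability are the functions of $(\mathsf F,p)$ given by
$$\mathsf P=\int_{Y_s}W'(F)-p\int_{Y_f}A,\qquad \mathsf m=\int_{Y_f}J,\qquad \mathsf K\zeta=-\int_{Y_f}A^Tz .$$
We also set $\mathsf C=\partial_{\mathsf F}\mathsf P$, $\mathsf B=\partial_{\mathsf F}\mathsf m$ and $\mathsf M=\partial_p\mathsf m$.

\begin{lemma}\label{l:cell}
There is a ball $\mathcal O$ centered at $(I,0)$ on whose closure \eqref{cell1} has a unique small solution and \eqref{cell2} has a unique solution. They are smooth in $(\mathsf F,p,\zeta,y)$, up to $\Gamma_Y$ from each side. Moreover $\partial_p\mathsf P=-\mathsf B$, the tensors $\mathsf C$ and $\mathsf K$ are symmetric, $\mathsf M\ge c$, $\mathsf K\ge cI$, and
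\begin{equation}\label{Ccoer}
(\mathsf C\nabla u,\nabla u)\ge c\|\nabla u\|^2\qquad(u\in H^1(\T^3))
\end{equation}
whenever $\mathsf C$ is evaluated on a function $\T^3\to\mathcal O$.
\end{lemma}

\begin{proof}
Consider the map
\begin{equation}\label{cellmap}
(w|_{Y_s},\lambda)\mapsto\big(-\dv_yW'(F)-\lambda,\ (W'(F)+pA)N\big)
\end{equation}
from $\{w\in H^4(Y_s):\int w=0\}\times\R^3$ to $H^2(Y_s)\times H^{5/2}(\Gamma_Y)$. Periodic infinitesimal rigid motions of a connected lift are constant. By \eqref{W} and Korn's inequality, the derivative of \eqref{cellmap} at $\mathsf F=I$, $p=0$, $w=0$ is therefore a coercive traction problem, and it is an isomorphism. The implicit function theorem gives a unique small zero. Since $\dv_yA=0$ we have $\int_{\Gamma_Y}AN=0$, so that $\lambda=0$. The linearization at this zero is the traction problem for $W+p\det$, which is still coercive. Elliptic regularity \cite{ADN} gives smoothness in $y$, and then the implicit function theorem in each $H^m$ gives smooth dependence on the parameters. In the variable $\mathsf Fy+w(y)$, \eqref{cell2} is the periodic Stokes problem with no-slip condition.

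The field $w$ is a critical point of $\int_{Y_s}W(F)-p\int_{Y_f}J$. If $\mathsf G(\mathsf F,p)$ is the critical value, then $\mathsf P=\partial_{\mathsf F}\mathsf G$ and $\mathsf m=-\partial_p\mathsf G$. Hence $\mathsf C$ is symmetric and $\partial_p\mathsf P=-\mathsf B$. At $(I,0)$,
$$\mathsf CG:G=\min_w\int_{Y_s}W''(I)(G+\nabla w):(G+\nabla w)\ge c|\sym G|^2,$$
because $Gy+w$ can be rigid on the lift of $Y_s$ only if $\sym G=0$. At the same point, $w_p=\partial_pw$ satisfies $\int_{Y_s}W''(I)\nabla w_p:\nabla\varphi=\int_{Y_f}\dv\varphi$ for all periodic $\varphi$. It is thus not constant on $Y_s$, and $\varphi=w_p$ gives $\mathsf M>0$. Finally $\mathsf K\zeta\cdot\zeta'=\int_{Y_f}M\nabla z:\nabla z'$, where $z'$ corresponds to $\zeta'$. If $z=0$, then $\zeta\cdot y+\varpi$ is constant on the lift of $Y_f$, so $\zeta=0$. We conclude by Korn's inequality on $\T^3$, after shrinking $\mathcal O$.
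\end{proof}

The \emph{finite-strain Biot system} for the displacement $u(t,x)$ and the pore pressure $p(t,x)$ is
\begin{equation}\label{biot}
\begin{aligned}
\dv\mathsf P(I+\nabla u,p)+|Y_s|f&=0,\\
\partial_t\,\mathsf m(I+\nabla u,p)&=\dv\big(\mathsf K(I+\nabla u,p)\nabla p\big).
\end{aligned}
\end{equation}
It is unchanged if a function of $t$ is added to $u$. We always choose this function so that the total momentum vanishes:
\begin{equation}\label{mom}
\int_{\T^3}\Big[(\rho_s|Y_s|+\rho_f\mathsf m)\,u_t-\rho_f(I+\nabla u)\mathsf K\nabla p\Big]dx=0 .
\end{equation}
For a solution $(u,p)$, we denote by $w_0,z_0,\varpi_0$ the solutions of \eqref{cell1} and \eqref{cell2} with parameters $(I+\nabla u,p,\nabla p)(t,x)$. They are functions of $(t,x,y)$.

\section{The main theorems}\label{s:main}

The ball $\mathcal O$ is reduced once more in Section \ref{s:adm}. It depends only on the cell and on the material laws.

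\begin{theorem}\label{main}
Let $t_0<0<T$, and let $(u,p)$ be a smooth solution of \eqref{biot}--\eqref{mom} on $[t_0,T]\times\T^3$ such that $(I+\nabla u,p)$ takes its values in $\mathcal O$. There are $\e_0>0$ and $C$ such that, for $\e=1/n\le\e_0$, problem \eqref{ale} has a solution on $[0,T]$ with
\begin{equation}\label{error}
\begin{aligned}
&|\eta-\Id-u|+\big|\nabla\eta-I-\nabla u-(\nabla_yw_0)(t,x,x/\e)\big|\\
&\qquad+\big|v-u_t-z_0(t,x,x/\e)\big|+1_{\Omega_f}|q-p|\le C\e
\end{aligned}
\end{equation}
in both phases, for all $t\in[0,T]$. It is the only solution with its initial data $\eta(0)$, $v(0)$. If $f$, $u$ and $p$ vanish for $t\le0$, these data are $\eta(0)=\Id$ and $v(0)=0$.
\end{theorem}

The second theorem assumes nothing about the limit system.

\begin{theorem}\label{main2}
Let $f$ be smooth, vanish for $t\le0$, and have zero spatial mean.

\textup{(i)} For some $T>0$ there is a solution $(u,p)$ as in Theorem \ref{main} which vanishes for $t\le0$. In particular, for all small $\e$, the solution of \eqref{ale} starting from rest exists on $[0,T]$ and satisfies \eqref{error}.

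\textup{(ii)} There are $\gamma,c_*>0$, depending only on the cell and the material laws, with the following property. Suppose that $f$ has compact support and $\|\cosh(\gamma t)f\|_{H^3(\R\times\T^3)}\le c_*$. Then $(u,p)$ exists for all time, and $\nabla u$, $u_t$ and $p$ tend to zero exponentially. For every $\beta>0$ there are $\e_0$ and $C$ such that, for $\e\le\e_0$, the solution of \eqref{ale} starting from rest exists on $[0,\e^{-\beta}]$ and satisfies \eqref{error} on this whole interval.
\end{theorem}

\begin{remark}
Theorem \ref{main} restricts only the values of the strain and pressure. The time $T$, the velocity and the pressure gradient may be arbitrarily large. Since $\eta(t)$ is bi-Lipschitz uniformly in $\e$, no pore closes and the skeleton does not touch itself.
\end{remark}

\begin{remark}
The limit is nonlinear even for the linear elastic law of \cite{CS1}. For instance, if $W'(aI)=-pa^2I$, then $w=0$ solves \eqref{cell1} with $\mathsf F=aI$, and \eqref{cell2} gives $\mathsf K(aI,p)=a^3\mathsf K(I,0)$.
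\end{remark}

\section{A set of admissible motions}\label{s:adm}

From now on $\mathcal I=[t_0,T]$, where $T$ may depend on $\e$ subject to
\begin{equation}\label{length}
T_1:=1+T-t_0\le C\e^{-\beta}
\end{equation}
for a fixed $\beta\ge0$. Let $\delta_0$ be the small constant of Lemma \ref{l:forms} below.

\begin{definition}
A motion on $\mathcal I$ is admissible, with constant $C_0$, if
\begin{equation}\label{adm1}
|F-I|\le\delta_0,\qquad |q|\le\delta_0,\qquad \e|\nabla F|\le C_0,
\end{equation}
and if there is a function $\sigma(t)$ with $\sigma\le C_0$ and $\int_{\mathcal I}\sigma\le C_0$ such that
\begin{equation}\label{adm2}
|F_t|+|F_{tt}|+|q_t|+|\nabla q|+|v_t|+|z|+|z_t|+\e|\nabla z|+\e|\nabla z_t|\le\sigma(t).
\end{equation}
The inequalities are required pointwise in each phase where their terms are defined.
\end{definition}

No smallness is required of $C_0$. Note that $\nabla v=F_t+\nabla z$ may be of order $1/\e$. We shrink $\mathcal O$ so that the solution of \eqref{cell1} satisfies $|F-I|+|p|\le\delta_0/2$ for $(\mathsf F,p)\in\mathcal O$.

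For a Banach space $\mathcal B$, let $C^\infty_+(\mathcal B)$ be the space of smooth functions $(-\infty,T]\to\mathcal B$ which vanish for $t\le t_0$. We write $|\cdot|_{k,m}$ for the norm of $C^k((-\infty,T];\mathcal B)$ when $\mathcal B$ is $\mathcal H^m$ or $\mathcal G^m$, and put $|\cdot|_k=|\cdot|_{k,3}$. The Landau--Kolmogorov inequality on a half-line gives
\begin{equation}\label{LK}
|U|_j\le C|U|_i^{\frac{k-j}{k-i}}|U|_k^{\frac{j-i}{k-i}}\qquad(i<j<k),
\end{equation}
with $C$ independent of $T$ and $\mathcal B$.

Fix a family of motions $X^a=(\eta^a,v^a,q^a)$, depending on $\e$, such that
\begin{equation}\label{Xa}
\parbox{0.85\textwidth}{$X^a$ is admissible with $\frac34\delta_0$ in place of $\delta_0$ and with a constant independent of $\e$, and each time derivative of order $k\ge0$ of $\nabla\eta^a$, $v^a$, $\nabla v^a$, $q^a$ is bounded by $C_\e$ in $H^3_{\rm pw}$.}
\end{equation}
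Such a family is constructed in Section \ref{s:app}. For $U=(\tilde v,\tilde q)\in C^\infty_+(\mathcal H^3)$, let
$$X^a+U=\Big(\eta^a+\E\int_{t_0}^t\tilde v,\ v^a+\tilde v,\ q^a+\tilde q\Big),$$
and set
$$\mathcal U=\{U\in C^\infty_+(\mathcal H^3):|U|_2\le\e^{\kappa_0}\}.$$
By the Sobolev inequality, we can choose $\kappa_0\ge1$, depending only on $\beta$, so that for small $\e$ the addition of $U\in\mathcal U$ changes $\eta$, $v$ and all the quantities in \eqref{adm1}--\eqref{adm2} by at most $\e/T_1$. The motions $X^a+U$ are then admissible with a common constant $C_0$. From here on $c$ and $C$ may depend on $C_0$.

\section{The basic linear problem}

Let $X$ be admissible. A variation $Z=(V,\pi)$ of $(v,q)$ produces the variation $\xi=\E\int_{t_0}^tV$ of $\eta$, and the variation $V-\E V$ of $z$. We denote by $\dot A$ and $\dot M$ the derivatives of $\cof F$ and $M(F)$ in the direction $\nabla\xi$. Define
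\begin{align*}
a(\xi,\phi)&=(W''(F)\nabla\xi,\nabla\phi)_s-(q\dot A,\nabla\phi)_f,\\
b(\xi,V;\phi)&=\e^2(\dot M\nabla v,\nabla\phi)_f+\e^2\rho_f\big((A:\nabla\xi)v_t+\nabla V\,A^Tz,\ \phi\big)_f\\
&\quad+\e^2\rho_f\big(\nabla v\,[\dot A^Tz+A^T(V-\E V)],\ \phi\big)_f .
\end{align*}
The linearized problem $\Phi'(X)Z=(\ell,g)$ is
\begin{subequations}\label{lin}
\begin{gather}
\e^2(\varrho V_t,\phi)+a(\xi,\phi)+(\e^2M\nabla V-\pi A,\nabla\phi)_f+b(\xi,V;\phi)=\ell(\phi),\label{lin.a}\\
A:\nabla V+\dot A:\nabla v+\alpha\pi=g\quad\text{in }\Omega_f,\label{lin.b}
\end{gather}
\end{subequations}
for all $\phi\in H^1(\T^3)$, with $\alpha=0$. The penalized problems with $0<\alpha\le1$ serve to construct its solution.

\begin{theorem}\label{t:lin}
There is an absolute integer $r\ge2$ with the following property. Let $\e$ be small and $X=X^a+U$ with $U\in\mathcal U$. For each $d=(\ell,g)\in C^\infty_+(\mathcal G^3)$, problem \eqref{lin} with $\alpha=0$ has a unique solution $Z\in C^\infty_+(\mathcal H^3)$, and
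\begin{equation}\label{tame}
|Z|_k\le C_\e\big(|d|_{k+r}+|U|_{k+r}|d|_r\big)\qquad(k\ge0).
\end{equation}
If $d$ vanishes for $t\le t_1$, so does $Z$.
\end{theorem}

The next two sections prove this theorem.

\section{Preliminary results}

\subsection{Extension and divergence results}
The following facts are close to the extension theorems of \cite{ACDP,OSY} and to the restriction operator of Tartar (see the appendix of \cite{SP}). We prove them in the form that we need.

\begin{lemma}\label{l:geo}
\textup{(i)} For $\phi\in H^1(\T^3;\R^3)$,
\begin{gather}
\|\nabla\E\phi\|\le C\|\sym\nabla\phi\|_s,\qquad \|\nabla\E\phi\|_f\le\|\nabla\phi\|_f\le C\|\sym\nabla\phi\|_f,\label{korn}\\
\|\phi-\E\phi\|\le C\e\|\nabla\phi\|_f .\label{poin}
\end{gather}

\textup{(ii)} There is a linear map $\mathcal T$, defined on the fields $\omega\in L^2(\T^3)$ which vanish in $\Omega_s$ and have $\dv\omega\in L^2(\T^3)$, such that $\mathcal T\omega\in H^1_0(\Omega_f)$ and
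$$\dv\mathcal T\omega=\dv\omega,\qquad \|\mathcal T\omega\|+\e\|\nabla\mathcal T\omega\|\le C\big(\|\omega\|+\e\|\dv\omega\|\big).$$
The constants depend only on the cell.
\end{lemma}

\begin{proof}
Dilate by $n=1/\e$ and work with $n$-periodic functions on $\R^3$. Let $\widetilde Y$ be the lift of either phase. Since it is connected, it has a bounded connected Lipschitz subdomain $O$ containing $\widetilde Y\cap(-2,2)^3$: take a component of its intersection with a large ball whose boundary is transversal to $\partial\widetilde Y$. Let $\chi_k=\chi(\cdot-k)$, $k\in\mathbb Z^3$, be a smooth partition of unity with $\chi$ supported in $(-1,1)^3$.

(i) Korn's inequality gives infinitesimal rigid motions $R_k$ with
$$\|\phi-R_k\|_{H^1(O+k)}\le C\mu_k,\qquad \mu_k:=\|\sym\nabla\phi\|_{L^2(O+k)} .$$
Let $\phi_k$ be $R_k$ plus a bounded $H^1$ extension of $(\phi-R_k)|_{O+k}$, and let $\tilde\phi=\sum\chi_k\phi_k$. With periodic choices, $\tilde\phi$ is periodic, and it equals $\phi$ in $\widetilde Y$. If the supports of $\chi_k$ and $\chi_l$ meet, then $O+k$ and $O+l$ both contain $\widetilde Y\cap(k+(-1,1)^3)$. Hence $|R_k-R_l|\le C(\mu_k+\mu_l)$ on the support of $\chi_k$. Writing $\tilde\phi-R_k=\sum_l\chi_l(\phi_l-R_k)$ there and summing over a period, we find that $\|\sym\nabla\tilde\phi\|^2\le C\sum\mu_k^2$. On a torus $\|\nabla\tilde\phi\|^2\le2\|\sym\nabla\tilde\phi\|^2$. Since $\E\phi$ minimizes the Dirichlet integral in $\Omega_f$, \eqref{korn} follows. Estimate \eqref{poin} is Poincar\'e's inequality in each cell, as $\phi-\E\phi$ vanishes in the solid.

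(ii) Take the fluid phase. The function $\dv(\chi_k\omega)$ vanishes outside $O+k$ and has zero integral. The Bogovski\u\i\ operator of $O+k$ \cite[Section III.3]{Ga} writes it as the divergence of a field in $H^1_0(O+k)$, whose norm is at most $C\|\dv(\chi_k\omega)\|$. Let $\mathcal T\omega$ be the sum of these fields, and undo the dilation.
\end{proof}

\subsection{Consequences for admissible motions}

\begin{lemma}\label{l:forms}
There is $\delta_0\in(0,\frac12)$, depending only on the cell and on $W$, such that every admissible motion has the following properties.

\textup{(i)} The form $a$ is symmetric. It is bounded by $C\|\nabla\xi\|\|\nabla\phi\|$, and its time derivative is bounded by $C\sigma\|\nabla\xi\|\|\nabla\phi\|$. If $\xi=\E\xi$, then $a(\xi,\xi)$ and $(W''(F)\nabla\xi,\nabla\xi)_s$ are both at least $c\|\nabla\xi\|^2$.

\textup{(ii)} $(M\nabla V,\nabla V)_f\ge c\|\nabla V\|_f^2$.

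\textup{(iii)} If $\phi\in H^1_0(\Omega_f)$, then $|a(\xi,\phi)|\le C\sigma\|\nabla\xi\|\|\phi\|$.

\textup{(iv)} There are linear maps $R(t):L^2(\Omega_f)\to H^1(\T^3)$ such that $A:\nabla Rg=g$ in $\Omega_f$. The norms of $R$ and $R_t$ are at most $C$.

\textup{(v)} $|b(\xi,V;\phi)|\le C\sigma\big[\|\nabla\xi\|\,\e\|\nabla\phi\|_f+(\|\nabla\xi\|+\e\|\nabla V\|_f)\,\e\|\phi\|\big]$.
\end{lemma}

\begin{proof}
We have $\dot A:\nabla\phi=\det''(F)[\nabla\xi,\nabla\phi]$, so $a$ is symmetric. The lower bounds in (i) and (ii) follow from \eqref{W} and \eqref{korn} when $F=I$ and $q=0$, and they persist for small $\delta_0$.

Differentiating the Piola identity $\dv\cof\nabla\eta=0$ gives
\begin{equation}\label{piola}
\dv\dot A=0
\end{equation}
in the sense of distributions. By approximation this holds for Lipschitz $\eta$ and $\xi\in H^1$. For $\phi\in H^1_0(\Omega_f)$ we may test \eqref{piola} with $q\phi$. We obtain $a(\xi,\phi)=(\dot A\nabla q,\phi)_f$, which gives (iii).

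For (iv), extend $g$ to $\Omega_s$ by a constant so that the extension $\bar g$ has zero mean, and put $R_0g=\nabla\Delta^{-1}\bar g$. The operator $Q:g\mapsto A:\nabla R_0g$ on $L^2(\Omega_f)$ is within $C\delta_0$ of the identity. Take $R=R_0Q^{-1}$.

Finally, (v) follows term by term from \eqref{adm2}, the bound $\e|\nabla v|\le\sigma$, and \eqref{poin}.
\end{proof}

We also take $\delta_0$ so small that $W''(F)$ and $M(F)$ are uniformly positive on rank-one matrices.

\section{Estimates for \eqref{lin}}\label{s:est}

\subsection{An energy inequality which is uniform in $\e$}
Write the right-hand side of \eqref{lin.a} as
\begin{equation}\label{split}
\ell(\phi)=\e(h,\phi)+\e(G,\nabla\phi)_f+(H,\nabla\phi)_s,
\end{equation}
and set
\begin{gather*}
E=\e^2\|V\|^2+\|\nabla\xi\|^2,\qquad \D=\e^2\|\nabla V\|_f^2,\\
\mathsf d=\|G\|+\|H\|+\|H_t\|+\|g\|,\qquad \mathsf e=\|h\|+\e\|g_t\| .
\end{gather*}

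\begin{lemma}\label{l:energy}
Let $X$ be admissible, $0\le\alpha\le1$, and let $\e$ be small in terms of $C_0$. Let $Z\in C^1(\mathcal I;\mathcal H^0)$ solve \eqref{lin}, with data of class $C^1$ in time. Suppose that $V$, $H$ and $g$ vanish at $t_0$. Then
\begin{equation}\label{energy}
E(t)+\int_{t_0}^t\D\le C\int_{t_0}^t\Big[\sigma E+\mathsf d^2+(\mathsf d+\mathsf e)\big(E^{1/2}+\|g\|\big)\Big],
\end{equation}
where $C$ is independent of $\e$, $\alpha$ and $T$.
\end{lemma}

\begin{proof}
\step{Step 1. The test function.}
In \eqref{lin.b} we have $\dot A:\nabla v=\dot A:F_t+\dot A:\nabla z$. The second term has size $|\nabla\xi|/\e$. By \eqref{piola} it equals $\dv(\dot A^Tz)$, and $\dot A^Tz$ vanishes in the solid. We may therefore define
$$\psi_1=R(\dot A:F_t),\qquad \psi_2=A^{-T}\mathcal T(\dot A^Tz),\qquad \psi_3=-Rg,$$
and $\psi=\psi_1+\psi_2+\psi_3$, $\phi=V+\psi$. The field $\psi_2$ lies in $H^1_0(\Omega_f)$, and $A:\nabla\psi_2=\dv(A^T\psi_2)=\dot A:\nabla z$. Thus $A:\nabla\phi=-\alpha\pi$, and
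\begin{equation}\label{e1}
-(\pi A,\nabla\phi)_f=\alpha\|\pi\|^2\ge0 .
\end{equation}
Lemmas \ref{l:geo}(ii) and \ref{l:forms}(iv), with \eqref{adm1} and \eqref{adm2}, give
\begin{equation}\label{psi}
\|\psi_1\|_{H^1}+\|\psi_2\|+\e\|\nabla\psi_2\|\le C\sigma E^{1/2},\qquad \|\psi_3\|_{H^1}\le C\|g\| .
\end{equation}
The fields $\psi_1$ and $\psi_2$ depend on $\nabla\xi$ only through its values in $\Omega_f$. There $\|\nabla\xi_t\|_f=\|\nabla\E V\|_f\le\|\nabla V\|_f$. Since $\mathcal T$ does not depend on $t$, the same lemmas give
\begin{equation}\label{psit}
\e\|\psi_t\|\le C\sigma(E^{1/2}+\D^{1/2})+C(\mathsf d+\mathsf e).
\end{equation}
From \eqref{psi} we also have
\begin{equation}\label{phi}
\e\|\phi\|\le C(E^{1/2}+\|g\|),\qquad \e\|\nabla\phi\|_f\le C(\D^{1/2}+E^{1/2}+\|g\|).
\end{equation}

\step{Step 2. The terms of \eqref{lin.a}.}
Let $\mathcal R$ denote any quantity bounded in absolute value by
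$$C\Big[\sigma E+(\sigma E^{1/2}+\mathsf d)\D^{1/2}+(\mathsf d+\mathsf e)(E^{1/2}+\|g\|)\Big].$$
Since $|\varrho_t|\le C\sigma$, estimates \eqref{psi} and \eqref{psit} give
$$\e^2(\varrho V_t,\phi)=\frac d{dt}\Big[\frac{\e^2}2(\varrho V,V)+\e^2(\varrho V,\psi)\Big]+\mathcal R .$$
For the elastic term we decompose
$$\phi=\xi_t+\big[(V-\E V)+\psi_2\big]+\big[\psi_1+\psi_3\big].$$
The first bracket lies in $H^1_0(\Omega_f)$. By \eqref{poin} and \eqref{psi}, its $L^2$ norm is at most $C(\D^{1/2}+E^{1/2})$, and we apply Lemma \ref{l:forms}(iii) to it. We apply Lemma \ref{l:forms}(i) to the other two parts. The result is
$$a(\xi,\phi)=\frac12\frac d{dt}a(\xi,\xi)+\mathcal R .$$
By Lemma \ref{l:forms}(ii) and \eqref{psi}, $\e^2(M\nabla V,\nabla\phi)_f\ge c\D+\mathcal R$. By Lemma \ref{l:forms}(v) and \eqref{phi}, $b(\xi,V;\phi)=\mathcal R$. In the solid $\phi=\xi_t+\psi_1+\psi_3$, so \eqref{psi} and \eqref{phi} give
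$$\ell(\phi)=\frac d{dt}(H,\nabla\xi)_s+\mathcal R .$$

\step{Step 3. Integration.}
With \eqref{e1}, we have shown that $\frac d{dt}\tilde E+c\D\le\mathcal R$, where
$$\tilde E=\frac{\e^2}2(\varrho V,V)+\frac12a(\xi,\xi)+\e^2(\varrho V,\psi)-(H,\nabla\xi)_s .$$
Now $\e^2|(\varrho V,\psi_1+\psi_2)|\le C\e E$. For small $\e$ it follows that
$$\tilde E\ge cE-C\big(\|H\|^2+\e^2\|g\|^2\big).$$
Moreover $\tilde E(t_0)=0$, $\|H(t)\|^2\le\int_{t_0}^t\mathsf d^2$ and $\e^2\|g(t)\|^2\le2\int_{t_0}^t\mathsf e\|g\|$. We integrate in time and absorb $\D^{1/2}$ by Young's inequality, using $\sigma^2\le C_0\sigma$. This gives \eqref{energy}.
\end{proof}

Taking $\phi=R\pi$ in \eqref{lin.a}, we also obtain at each time
\begin{equation}\label{press}
\|\pi\|\le C\big(\e^2\|V_t\|+E^{1/2}+\D^{1/2}+\|h\|+\|G\|+\|H\|\big).
\end{equation}

\subsection{Time derivatives and existence}
Let $X=X^a+U$ with $U\in\mathcal U$, and put $\mathsf a_j=1+|U|_{j+2}$. By \eqref{LK}, $\mathsf a_i\mathsf a_j\le C\mathsf a_{i+j}$. The coefficients of \eqref{lin} are smooth functions of $F$, $q$, $z$, $\nabla v$ and $v_t$, and $H^3_{\rm pw}$ is an algebra. The chain rule and \eqref{LK} therefore bound their time derivatives of order at most $j+1$ by $C_\e\mathsf a_j$ in $H^3_{\rm pw}$. For $d\in C^\infty_+(\mathcal G^m)$, set
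\begin{equation}\label{Theta}
\Theta^m_k=\sum_{j=0}^k\mathsf a_j|d|_{k-j+1,m},\qquad\text{so that}\quad \mathsf a_j\Theta^m_{k-j}\le C\Theta^m_k .
\end{equation}

\begin{lemma}\label{l:time}
For $d\in C^\infty_+(\mathcal G^0)$, problem \eqref{lin} with $\alpha=0$ has a unique solution $Z\in C^\infty_+(\mathcal H^0)$, and $|Z|_{k,0}\le C_\e\Theta^0_{k+2}$. If $d=0$ for $t\le t_1$, then $Z=0$ for $t\le t_1$.
\end{lemma}

\begin{proof}
\step{Step 1. The penalized problem.}
Fix $\e$ and $\alpha>0$, and eliminate $\pi$ by \eqref{lin.b}. This adds the nonnegative form $\alpha^{-1}(A:\nabla V,A:\nabla\phi)_f$ to the viscous form. Use the Galerkin method for $V$ in $H^1(\T^3)$. The approximations are smooth in time and vanish for $t\le t_0$. Differentiate the equation $k$ times and test it with $\partial_t^kV$, which equals $\partial_t^{k+1}\xi$ in the solid. The inertial and solid terms give the derivative of an energy controlling $\|\partial_t^kV\|^2+\|\nabla\partial_t^k\xi\|^2$. The commutators with $W''(F)$ and the term containing $H$ are integrated by parts in time. All remaining terms are absorbed by this energy, by the viscous term and by the lower orders, with constants depending on $\e$ and $\alpha$. Gronwall's inequality and induction on $k$ yield a solution $Z\in C^\infty_+(\mathcal H^0)$.

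\step{Step 2. Estimates independent of $\alpha$.}
Let $Z\in C^\infty_+(\mathcal H^0)$ be a solution with $0\le\alpha\le1$. Denote $\partial_t^k$ applied to $V,\xi,\pi$ by a superscript $k$, and put
$$\mathcal N_k^2=\int_{\mathcal I}\Big[\sum_{j\le k}\big(\|V^j\|^2+\|\nabla V^j\|_f^2+\|\nabla\xi^j\|^2\big)+\sum_{j\le k-1}\|\pi^j\|^2\Big].$$
We prove by induction that $\mathcal N_k\le C_\e\Theta^0_k$. The pair $(V^k,\pi^k)$ solves \eqref{lin} with data $h_k,G_k,H_k,g_k$. These are the $k$th derivatives of the data plus commutators, the fluid stress commutators being placed in $G_k$. Let $E_k,\D_k,\mathsf d_k,\mathsf e_k$ be the corresponding quantities in \eqref{energy}.

Let $\Lambda$ denote any nonnegative function of time such that
$$\|\Lambda\|_{L^2(\mathcal I)}\le C_\e\Big(|d|_{k+1,0}+\sum_{j=1}^k\mathsf a_j\mathcal N_{k-j}\Big)\le C_\e\Theta^0_k .$$
The last inequality is the induction hypothesis together with \eqref{Theta}. Expand $h_k$, $G_k$, $H_k$, $\partial_tH_k$, $g_k$ and $\partial_tg_k$ by the Leibniz rule, and recall that $\|\nabla\xi^k\|_f\le\|\nabla V^{k-1}\|_f$. Every term has $L^2$ norm at most $\Lambda$, with four exceptions when $k\ge1$. Up to sign, they are
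\begin{gather*}
k\e\varrho_tV^k\ \text{ in }h_k,\qquad k\e^{-1}\pi^{k-1}A_t\ \text{ in }G_k,\\
k\,\partial_t[W''(F)]\nabla\xi^k\ \text{ in }\partial_tH_k,\qquad kA_t:\nabla V^k\ \text{ in }\partial_tg_k .
\end{gather*}
Each contains a coefficient bounded by $C\sigma$. By \eqref{press} at order $k-1$,
\begin{equation}\label{pk}
\|\pi^{k-1}\|\le C\e^2\|V^k\|+\Lambda\le C\e E_k^{1/2}+\Lambda ,
\end{equation}
which compensates the factor $\e^{-1}$ in $G_k$. Hence
$$\mathsf d_k\le C\sigma E_k^{1/2}+\Lambda,\qquad \mathsf e_k\le C\sigma\big(E_k^{1/2}+\D_k^{1/2}\big)+\Lambda,\qquad \|g_k\|\le\Lambda .$$
Insert these bounds in \eqref{energy}, absorb $\D_k$, and use $\Lambda E_k^{1/2}\le E_k/T_1+T_1\Lambda^2$. We find
$$E_k(t)+\frac12\int_{t_0}^t\D_k\le C\int_{t_0}^t\big(\sigma+T_1^{-1}\big)E_k+CT_1\int_{\mathcal I}\Lambda^2 .$$
Since $\int_{\mathcal I}(\sigma+T_1^{-1})\le C_0+1$, the factor in Gronwall's inequality is independent of $\e$. With \eqref{length} and \eqref{pk}, this proves $\mathcal N_k\le C_\e\Theta^0_k$.

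\step{Step 3. Conclusion.}
As $V^k=\xi^{k+1}$ in the solid, integration in time gives $|Z|_{k,0}\le C_\e\mathcal N_{k+2}$. The bounds are independent of $\alpha$, so a weak limit as $\alpha\to0$ is a solution with $\alpha=0$. Uniqueness and the last assertion follow from \eqref{energy} and \eqref{press}.
\end{proof}

\subsection{Regularity in space, and proof of Theorem \ref{t:lin}}
We prove by induction on $m\le3$ that there are absolute integers $r_m$ such that
\begin{equation}\label{Rm}
|Z|_{k,m}\le C_\e\Theta^m_{k+r_m}\qquad\text{for all $k$ and all }d\in C^\infty_+(\mathcal G^m).
\end{equation}
The case $m=0$ is Lemma \ref{l:time}. Let $m\ge1$. Call a function \emph{controlled} in a space if its $C^k$ norm with values in that space is at most $C_\e\Theta^m_{k+j}$ for all $k$, with some absolute integer $j$. By induction, $Z$ is controlled in $\mathcal H^{m-1}$. Since $m-1\le2$, the space $H^2_{\rm pw}$ multiplies $H^{m-1}_{\rm pw}$ into itself. In view of \eqref{Theta}, control in $H^{m-1}_{\rm pw}$ is therefore preserved under multiplication by the coefficients of \eqref{lin} and by their first spatial derivatives.

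\step{Step 1. Tangential derivatives.}
Let $\tau(x)=\tau_0(x/\e)$, where $\tau_0$ is a smooth periodic vector field tangent to $\Gamma_Y$. Its flow $\Xi_\theta$ preserves both phases. For $0<|\theta|\le\e$, put $(V_\theta,\pi_\theta,\xi_\theta)=(V,\pi,\xi)\circ\Xi_\theta$.

A change of variables shows that this triple satisfies a system of the form \eqref{lin}, with $V_\theta-\partial_t\xi_\theta$ in place of $V-\E V$. The new coefficients differ from the old ones by $O(\theta)$ in $H^2_{\rm pw}$, and the new data differ from the old ones by $O(\theta)$ in $\mathcal G^{m-1}$. Here and for their time derivatives, the implied constants are $C_\e$ times the norms in $H^3_{\rm pw}$ and $\mathcal G^m$.

Next, $\xi_\theta-\E\int V_\theta$ belongs to $H^1_0(\Omega_f)$. Since $\xi$ is harmonic in $\Omega_f$, its Laplacian is $\dv(\nabla\xi_\theta\,B_\theta)$ for a smooth matrix $B_\theta=O(\theta)$. Regularity for the Dirichlet problem shows that $\theta^{-1}(\xi_\theta-\E\int V_\theta)$ is controlled in $H^m(\Omega_f)$.

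It follows that $\theta^{-1}(V_\theta-V,\pi_\theta-\pi)$ solves the original problem \eqref{lin}, with data controlled in $\mathcal G^{m-1}$ uniformly in $\theta$. Apply \eqref{Rm} at level $m-1$, use \eqref{Theta}, and let $\theta\to0$. We conclude that $\tau\cdot\nabla Z$ is controlled in $\mathcal H^{m-1}$. Finitely many fields $\tau_0$ span all directions outside a collar of $\Gamma_Y$, and span all directions in the collar together with an extension of $N$. It remains to estimate the normal derivatives in the collar.

\step{Step 2. Normal derivatives.}
In the solid, \eqref{lin.a} reads $\dv(W''(F)\nabla\xi)=\e^2\rho_sV_t-h_0+\dv H_0$. By Step 1, $[W''(F)(\partial_N^2\xi\otimes N)]N$ is controlled in $H^{m-1}(\Omega_s)$. The matrix acting on $\partial_N^2\xi$ is uniformly positive. Hence $\xi$ and $V=\xi_t$ are controlled in $H^{m+1}(\Omega_s)$, and $\xi=\E\xi$ is controlled in $H^{m+1}(\Omega_f)$.

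In the fluid, \eqref{lin.a} and the normal derivative of \eqref{lin.b} now show that
$$\e^2[M(\partial_N^2V\otimes N)]N-(\partial_N\pi)AN\qquad\text{and}\qquad AN\cdot\partial_N^2V$$
are controlled in $H^{m-1}(\Omega_f)$. The tensor $M$ is uniformly positive on rank-one matrices and $|AN|\ge c$. This linear system can therefore be solved for $(\e^2\partial_N^2V,\partial_N\pi)$, and its inverse is a smooth function of $F$ and $N$. This proves \eqref{Rm}.

Finally, \eqref{LK} and $|U|_2\le1$ give $\Theta^3_k\le C(|d|_{k+1}+|U|_{k+2}|d|_1)$. Theorem \ref{t:lin} follows with $r=r_3+2$. \qed

\section{The Biot system and the approximate solutions}\label{s:app}

We say that a smooth function on $t\ge t_0$ \emph{decays} if it and each of its derivatives tend to zero exponentially as $t\to\infty$, uniformly in the other variables.

\subsection{The linearized Biot system}
Let $(u,p)$ be a smooth solution of \eqref{biot}--\eqref{mom} with $(I+\nabla u,p)\in\mathcal O$. We consider two cases. In the \emph{finite case} it is defined on $[t_0,T]$. In the \emph{decaying case} it is defined on $[t_0,\infty)$, and $f$, $\nabla u$, $u_t$ and $p$ decay. The linearization of \eqref{biot}, with sources $H$, $\mu$ and $\mathbf j$, is
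\begin{equation}\label{LB}
\begin{gathered}
\dv(\mathsf C\nabla u'-\mathsf Bp')=\dv H,\qquad \mathfrak m=\mathsf B:\nabla u'+\mathsf Mp'+\mu,\\
\mathfrak m_t=\dv\big(\mathsf K\nabla p'+\mathsf K'[\nabla u',p']\nabla p+\mathbf j\big),
\end{gathered}
\end{equation}
where $\mathsf K'$ is the derivative of $\mathsf K$ with respect to $(\mathsf F,p)$.

\begin{lemma}\label{l:LB}
For smooth sources, \eqref{LB} has a smooth solution $(\nabla u',p')$ with $\mathfrak m(t_0)=0$. It vanishes on $[t_0,t_1]$ if the sources do. In the decaying case it decays if the sources do.
\end{lemma}

\begin{proof}
By \eqref{Ccoer}, the first equation gives $\nabla u'=\mathcal S(\mathsf Bp'+H)$, where $\mathcal S(t)$ is bounded, symmetric and nonnegative on $L^2$. The operator $p'\mapsto\mathsf Mp'+\mathsf B:\mathcal S(\mathsf Bp')$ is thus symmetric and uniformly positive. Let $\mathcal A(t)$ be its inverse. The system becomes
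$$\mathfrak m_t=\dv\big(\mathsf K\nabla\mathcal A\mathfrak m+\mathcal Q\mathfrak m+\mathbf j'\big),$$
where $\mathcal Q$ is bounded on $L^2$ and $\mathbf j'$ is determined by the sources. The operators $\mathcal S$, $\mathcal A$ and $\mathcal Q$ depend smoothly on the coefficients in $L^\infty$, and conjugating them by a translation amounts to translating the coefficients. All their iterated commutators with $\partial_t$ and $\partial_x$ are therefore bounded on $L^2$. In particular $\mathbf j'$ is smooth. In the decaying case, the norms of $\mathcal Q$ and of these commutators tend to zero exponentially, and $\mathbf j'$ decays.

The Galerkin method for the unknown $\mathcal A\mathfrak m$ gives a weak solution, and $\int\mathfrak m=0$. Let $\partial$ be a spatial derivative of order at most $k$. Since $\partial\mathfrak m$ has zero mean,
$$c\|\partial\mathfrak m\|^2\le(\mathcal A\partial\mathfrak m,\partial\mathfrak m)\le C\|\nabla\mathcal A\partial\mathfrak m\|\|\partial\mathfrak m\| .$$
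Apply $\partial$ to the equation and test with $\mathcal A\partial\mathfrak m$; difference quotients justify this by induction on $k$. For $\mathsf E_k=\sum_\partial(\mathcal A\partial\mathfrak m,\partial\mathfrak m)$ we obtain
$$\tfrac d{dt}\mathsf E_k+c\,\mathsf E_k\le\sigma_k(t)\,\mathsf E_k+C\|\mathbf j'\|_{H^k}^2 .$$
The function $\sigma_k$ is bounded, and is integrable in the decaying case. Gronwall's inequality gives the assertions for spatial derivatives, and the equation gives them for time derivatives.
\end{proof}

\subsection{Existence for the nonlinear Biot system}

\begin{lemma}\label{l:biot}
There are $\gamma,c_*>0$ such that, for $f$ as in Theorem \ref{main2}(ii), the system \eqref{biot}--\eqref{mom} has a smooth solution on $\R\times\T^3$ with values in $\mathcal O$. It vanishes for $t\le0$, and $\nabla u$, $u_t$ and $p$ decay.
\end{lemma}

\begin{proof}
Let $\mathcal X=\{g:\cosh(\gamma t)g\in H^3(\R\times\T^3)\}$ and $\mathcal X^1=\{g\in\mathcal X:\nabla_xg\in\mathcal X\}$. Both are Banach algebras embedded in $L^\infty$. Consider \eqref{LB} at the state $(u,p)=0$, where its coefficients are constant, together with the condition $\int\mathfrak m\,dx=0$.

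Take the Laplace transform in time, with variable $s$, and Fourier series in $x$. The zero mode satisfies $\mathsf M\hat p'=-\hat\mu$. For $k\in2\pi\mathbb Z^3\setminus\{0\}$, let $\mathcal S_k$ be the symbol of $\mathcal S$ and $m_k=\mathsf M+\mathsf B:\mathcal S_k\mathsf B\in[c,C]$. Then
$$(sm_k+\mathsf Kk\cdot k)\,\hat p'=-s(\hat\mu+\mathsf B:\mathcal S_k\hat H)+ik\cdot\hat{\mathbf j}.$$
For small $\gamma$ and $\operatorname{Re}s\ge-2\gamma$, we have $|sm_k+\mathsf Kk\cdot k|\ge c(|s|+|k|^2)$. Hence $(H,\mu,\mathbf j)\mapsto(\nabla u',p')$ is bounded from $\mathcal X^1\times\mathcal X^1\times\mathcal X$ to $\mathcal X^1$. It commutes with translations. By the Paley--Wiener theorem, it preserves the property of vanishing for $t\le0$.

The system \eqref{biot}, with $\int\mathsf m\,dx=|Y_f|$, is this linear system with the source $H=-|Y_s|\nabla\Delta^{-1}f$ and with further sources which are at least quadratic in $(\nabla u,p)$. The latter define a smooth map from a neighborhood of zero in $\mathcal X^1$ to $\mathcal X^1\times\mathcal X^1\times\mathcal X$. For small $f\in\mathcal X$, the contraction principle gives a unique small solution. It depends smoothly on $f$, and it vanishes for $t\le0$ if $f$ does.

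By uniqueness, the solution map commutes with small translations in $(t,x)$. The translates of $f\in C_c^\infty$ form a smooth family in $\mathcal X$. So the translates of $(\nabla u,p)$ form a smooth family in $\mathcal X^1$, which means that all its derivatives lie in $\mathcal X^1$. Finally, \eqref{mom} determines the time derivative of the mean of $u$, and shows that it decays.
\end{proof}

\subsection{Expansion to all orders}
We look for functions of $(t,x,y)$, to be evaluated at $y=x/\e$, of the form
\begin{equation}\label{ansatz}
\eta=x+u+\e w,\qquad v=u_t+\e w_t+z,\qquad q=p+\e\varpi .
\end{equation}
In this subsection $(u,p,w,z,\varpi)$ are formal power series in $\e$, and the given Biot solution is denoted by $(u_0,p_0)$. The coefficients are smooth in each phase. Those of $u$ and $p$ do not depend on $y$. Those of $w$ and $z$ are continuous, with $z=0$ in $\overline{Y_s}$, and $\int_{Y_s}w=0$, $\int_{Y_f}\varpi=0$.

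Put $D=\nabla_y+\e\nabla_x$, which represents $\e\nabla$, and
$$F=I+\nabla_xu+Dw,\qquad \omega=A^Tz,\qquad \mathcal J=\e^2\varrho v_t+\e\rho_f(Dv)\,\omega .$$
The stress is $P=W'(F)$ in $Y_s$ and $P=\e M(F)Dv-qA$ in $Y_f$. The Piola identity becomes $D\cdot A=0$. We introduce multipliers $\lambda_1(t,x)$, $\lambda_2(t,x)$, $\lambda_3(t)$, which are also formal series, and consider the system
\begin{subequations}\label{two}
\begin{gather}
\e(\mathcal J-f)-D\cdot P=\lambda_1\ \text{in }Y_s,\quad [PN]=0\ \text{on }\Gamma_Y,\quad D\cdot F=0\ \text{in }Y_f,\label{two.a}\\
\mathcal J-D\cdot(MDv)+A(\nabla_xp+D\varpi)=0,\quad \e J_t+D\cdot\omega=\lambda_2\quad\text{in }Y_f,\label{two.b}\\
\int(\mathcal J-\dv_xP)\,dy-|Y_s|f=\lambda_3,\qquad \int_{Y_f}(J_t+\dv_x\omega)\,dy=0,\label{two.c}\\
\iint\varrho v\,dx\,dy=0 .\label{two.d}
\end{gather}
\end{subequations}
Here $[\cdot]$ is the jump across $\Gamma_Y$. No negative power of $\e$ occurs.

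\begin{lemma}\label{l:series}
The system \eqref{two} has a formal solution with leading term $(u_0,p_0,w_0,z_0,\varpi_0)$ and with $\lambda_1=\lambda_2=\lambda_3=0$. If $f,u_0,p_0$ vanish for $t\le0$, so do all coefficients. In the decaying case the coefficients of $\nabla u$, $u_t$, $p$, $w$, $z$ and $\varpi$ decay.
\end{lemma}

\begin{proof}
\step{Step 1. Order zero.}
At $\e=0$ and with zero multipliers, \eqref{two.a}, \eqref{two.b} and \eqref{two.c} are \eqref{cell1}, \eqref{cell2} and \eqref{biot}. Since $Jz=F\omega$, and $\omega$ is divergence free in $y$ and vanishes on $\Gamma_Y$, we have $\int_{Y_f}Jz=(I+\nabla u_0)\int_{Y_f}\omega$. Hence \eqref{two.d} is \eqref{mom}.

\step{Step 2. Order $j\ge1$.}
The coefficient of $\e^j$ in \eqref{two} is the linearization of the order zero system, applied to the $j$th coefficients, plus known terms involving lower coefficients. We solve the four lines in turn.

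The linearization of \eqref{cellmap} is invertible, and so is the Dirichlet Laplacian in $Y_f$. Thus \eqref{two.a} determines $w_j$ and the $j$th coefficient of $\lambda_1$. The field $w_j$ is a known term plus the derivative of the solution of \eqref{cell1} in the direction $(\nabla u_j,p_j)$.

Next, \eqref{two.b} is a Stokes problem for $(z_j,\varpi_j)$. The coefficient of $\lambda_2$ takes care of the compatibility condition on the divergence. The solution is a known term plus the derivative of the solution of \eqref{cell2} in the direction $(\nabla u_j,p_j,\nabla p_j)$.

Substitute these expressions in \eqref{two.c}. Choose the coefficient of $\lambda_3$ so that the source in the first equation has zero mean, and write this source as a divergence. We obtain \eqref{LB} for $(\nabla u_j,p_j)$, which we solve by Lemma \ref{l:LB}.

Finally, the derivative of $\int u_j\,dx$ appears in \eqref{two.d} multiplied by the total mass, which is positive. This determines $\int u_j\,dx$, with initial value zero.

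When $f=0$, the zero series solves \eqref{two}, and $u$ enters \eqref{two} only through its derivatives. The known terms therefore vanish for $t\le0$, or decay, whenever the lower coefficients do. These properties pass to order $j$ by Lemma \ref{l:LB}.

\step{Step 3. The multipliers vanish.}
Integrate the second equation of \eqref{two.b} over $Y_f$. By \eqref{two.c} we get $\lambda_2=0$. Consequently
$$\mathcal J=\e^2(\varrho v)_t+\e\rho_fD\cdot(v\otimes\omega),$$
and \eqref{two.d} gives $\iint\mathcal J=0$. Since $\int f\,dx=0$, integration of \eqref{two.c} in $x$ gives $\lambda_3=0$. By the Piola identity, the first equation of \eqref{two.b}, multiplied by $\e$, is $\e\mathcal J-D\cdot P=0$ in $Y_f$. Integrate it over $Y_f$, integrate the first equation of \eqref{two.a} over $Y_s$, and add. The boundary terms cancel, and $|Y_s|\lambda_1=\e\lambda_3=0$.
\end{proof}

\begin{lemma}\label{l:app}
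In the finite case take $\beta=0$. In the decaying case take $T=\e^{-\beta}$, with any $\beta>0$. There is an absolute constant $\kappa_*$ with the following property. For each sufficiently large integer $L$ and all small $\e$, there is a motion $X^a$ on $\mathcal I$ which satisfies \eqref{Xa}, \eqref{error} and
\begin{equation}\label{res}
\|\Phi(X^a)\|_{C^k(\mathcal I;\mathcal G^3)}\le C_{k,L}\,\e^{L-\kappa_*}\qquad(k\ge0).
\end{equation}
The exponents in \eqref{Xa} do not depend on $L$. If $f,u_0,p_0$ vanish for $t\le0$, then $X^a=(\Id,0,0)$ for $t\le0$.
\end{lemma}

\begin{proof}
Truncate the series at order $L$. By Taylor's formula, \eqref{two.a} and \eqref{two.b} hold with zero multipliers and with errors $O(\e^{L+1})$, in every $C^k$ norm and uniformly in time. Evaluate \eqref{ansatz} at $y=x/\e$, and call the result $(\hat\eta,v^a,q^a)$. Each spatial derivative now costs at most a factor $1/\e$, and time derivatives cost nothing. Note that $A:\nabla v=J_t+\dv(A^Tz)$. It follows that \eqref{ale.b}, \eqref{ale.c} (with $z=v^a-\hat\eta_t$) and the equation $\Delta\hat\eta=0$ in $\Omega_f$ hold with errors $O(\e^{L-\kappa})$ in the required norms, where $\kappa$ is absolute.

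Put $\eta^a=\Id+\E(\hat\eta-\Id)$. Then $\eta^a_t=\E v^a$, because $v^a=\hat\eta_t$ in the solid. By regularity for the Dirichlet problem, $\eta^a-\hat\eta$ and its time derivatives are $O(\e^{L-\kappa})$ in $H^4_{\rm pw}$, with a larger absolute $\kappa$. This proves \eqref{res}.

In the ansatz, $\nabla q=\nabla_xp+D\varpi$, $\e\nabla z=Dz$ and $\e\nabla F=DF$. All the quantities in \eqref{adm1}--\eqref{adm2} are therefore bounded. By the choice of $\mathcal O$, both $|F-I|$ and $|q|$ are at most $\delta_0/2+C\e$. In the finite case we take $\sigma=C$. In the decaying case we take $\sigma=Ce^{-ct}+C\e^{L-\kappa}$, whose integral over $\mathcal I$ is bounded if $L\ge\kappa+\beta$. All the coefficients of the series are bounded on $\mathcal I$, including $u_j$, so \eqref{error} holds as well.
\end{proof}

\section{The iteration scheme for the nonlinear problem}\label{s:it}

Let $X^a$ be given by Lemma \ref{l:app}. Let $\vartheta(t)$ be smooth, equal to $0$ near $t_0$ and to $1$ for $t\ge0$. For $U\in\mathcal U$, put
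$$\Psi(U)=\Phi(X^a+U)-(1-\vartheta)\Phi(X^a),$$
extended by zero to $t<t_0$. Then $\Psi(U)\in C^\infty_+(\mathcal G^3)$. If $\Psi(U)=0$, the motion $X^a+U$ solves \eqref{ale} on $[0,T]$.

\begin{lemma}\label{l:NM}
If $L$ is large enough in terms of $\beta$, and $\e$ is small enough, there is $U\in\mathcal U$ with $\Psi(U)=0$. If $\Phi(X^a)=0$ for $t\le0$, then $U=0$ for $t\le0$.
\end{lemma}

\begin{proof}
We use the simplest form of the Nash--Moser scheme (compare \cite{SR,TZ}), and keep track of the constants.

\step{Step 1. The scheme.}
The map $\Psi$ is composed of linear maps, which have norm at most $C_\e$ and lose at most one time derivative, and of smooth pointwise functions acting in the algebra $H^3_{\rm pw}$. Suppose that $|U|_{2r}$ and $|U+Z'|_{2r}$ are at most $\e^{\kappa_0}$. By the chain rule and \eqref{LK},
\begin{equation}\label{Psi}
\begin{gathered}
|\Psi(U)|_k\le C_\e(1+|U|_{k+1}),\qquad |\Psi'(U)Z|_r\le C_\e|Z|_{2r},\\
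|\Psi(U+Z')-\Psi(U)-\Psi'(U)Z'|_r\le C_\e|Z'|_{2r}^2 .
\end{gathered}
\end{equation}

Let $k_*=28r$. Choose $\chi\in C_c^\infty(0,1)$ with integral one and with vanishing moments of orders $1,\dots,k_*$. For $\theta\ge1$ put $S_\theta Z(t)=\int\chi(s)Z(t-s/\theta)\,ds$. This operator uses only past values, so it acts on $C^\infty_+$. It satisfies
$$|S_\theta Z|_{k+2r}\le C\theta^{2r}|Z|_k,\qquad |Z-S_\theta Z|_{2r}\le C\theta^{2r-k_*}|Z|_{k_*}.$$
Starting from $U_0=0$, define
$$Z_i=-\Psi'(U_i)^{-1}\Psi(U_i),\qquad U_{i+1}=U_i+S_{\theta_i}Z_i,\qquad \theta_{i+1}=\theta_i^{3/2}.$$
Let $e_i=|\Psi(U_i)|_r$ and $n_{i,k}=1+|U_i|_{k+2r}$. As long as $|U_i|_{2r}\le\e^{\kappa_0}$ and $e_i\le1$, Theorem \ref{t:lin} and \eqref{Psi} give $|Z_i|_0\le C_\e e_i$ and $|Z_i|_k\le C_\e n_{i,k}$. Hence
\begin{equation}\label{it1}
|U_{i+1}-U_i|_{2r}\le C_\e\theta_i^{2r}e_i,\qquad n_{i+1,k}\le C_\e\theta_i^{2r}n_{i,k}.
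\end{equation}
Moreover, $\Psi(U_{i+1})$ is the sum of $\Psi'(U_i)(S_{\theta_i}-1)Z_i$ and a quadratic remainder. If also $|U_{i+1}|_{2r}\le\e^{\kappa_0}$, then
\begin{equation}\label{it2}
e_{i+1}\le C_\e\theta_i^{4r}e_i^2+C_\e\theta_i^{2r-k_*}n_{i,k_*}.
\end{equation}

\step{Step 2. Choice of the parameters.}
The exponents in the constants $C_\e$ do not depend on $L$. We can therefore fix $\kappa_1\ge\kappa_0$, depending only on $\beta$, such that for every $L$ and all small $\e$ the number $\theta_0=\e^{-\kappa_1}$ exceeds $2$ and the constants in \eqref{it1}--\eqref{it2} with $k=k_*$. Then we take $L>\kappa_*+12r\kappa_1$. By \eqref{res}, $e_0\le\theta_0^{-12r}$ for small $\e$.

We claim that for all $i$
$$e_i\le\theta_i^{-12r},\qquad n_{i,k_*}\le\theta_i^{6r},\qquad |U_{i+1}-U_i|_{2r}\le\theta_i^{-9r}.$$
The first two bounds hold for $i=0$. Suppose that they hold up to $i$. The third then follows from \eqref{it1}. It gives $|U_{i+1}|_{2r}\le2\theta_0^{-9r}\le\e^{\kappa_0}$, so that \eqref{it2} applies. We obtain
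$$n_{i+1,k_*}\le\theta_i^{8r+1}\le\theta_{i+1}^{6r},\qquad e_{i+1}\le2\theta_i^{1-20r}\le\theta_{i+1}^{-12r},$$
which proves the claim.

\step{Step 3. Convergence.}
Fix $\e$ and any $k$. The constant in \eqref{it1} is less than $\theta_i$ for large $i$, so $n_{i,k}=O(\theta_i^{6r})$. Hence $|U_{i+1}-U_i|_k=O(\theta_i^{9r})$. Take $k=3j$ and interpolate with $|U_{i+1}-U_i|_0\le\theta_i^{-9r}$. This gives $|U_{i+1}-U_i|_j=O(\theta_i^{-3r})$. Thus $U_i$ converges in every norm $|\cdot|_j$ to some $U\in\mathcal U$, and $\Psi(U)=0$. If $\Phi(X^a)=0$ for $t\le0$, every operation in the scheme preserves the property of vanishing for $t\le0$.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{main2}}\label{s:proof}

Under the assumptions of Theorem \ref{main}, apply Lemmas \ref{l:app} and \ref{l:NM} in the finite case. The motion $X=X^a+U$ solves \eqref{ale} on $[0,T]$. It satisfies \eqref{error}, because $X^a$ does and because $U\in\mathcal U$ changes $\eta$, $F$, $v$ and $q$ by at most $\e$. If $f,u,p$ vanish for $t\le0$, then $X=(\Id,0,0)$ for $t\le0$. Uniqueness is proved in the next section.

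For Theorem \ref{main2}(ii), Lemma \ref{l:biot} provides a Biot solution which falls under the decaying case. The same argument applies, with $t_0=-1$ and $T=\e^{-\beta}$.

For Theorem \ref{main2}(i), let $\chi\in C_c^\infty(\R)$ equal $1$ on $[-1,1]$. Since $f$ vanishes to infinite order at $t=0$, the load $\chi(t/T)f$ tends to zero in $H^3$ as $T\to0$. For small $T$, Lemma \ref{l:biot} applies to this load, which coincides with $f$ for $t\le T$. We conclude by Theorem \ref{main}. \qed

\section{Uniqueness}\label{s:uni}

Let $X$ be the solution constructed above, and let $\bar X$ be another solution on $[0,T']$, $T'\le T$, with the same $\eta(0)$ and $v(0)$. Put $V=\bar v-v$ and $\pi=\bar q-q$, so that $\xi=\bar\eta-\eta=\E\int_0^tV$. In this section constants may depend on $\e$ and on both solutions.

The pair $(V,\pi)$ solves \eqref{lin} at the admissible motion $X$, with $\alpha=0$, initial time $0$, and data given by the Taylor remainders. In the solid, $H$ is a smooth function of $F$ and $\nabla\xi$ which vanishes to second order at $\nabla\xi=0$. As $\nabla\xi_t$ is bounded, $|H|+|H_t|\le C|\nabla\xi|$. The fluid stress and the constraint are linear in $(\nabla v,q)$ for fixed $F$, so their remainders vanish when $\nabla\xi=0$. This gives
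$$|G|+|g|\le C|\nabla\xi|,\qquad |g_t|\le C(|\nabla\xi|+|\nabla\xi_t|)\qquad\text{in }\Omega_f .$$
The inertial remainder is supported in $\Omega_f$, and satisfies $|h|\le C(|\nabla\xi|+|\nabla V|)$ there. Therefore $\mathsf d\le CE^{1/2}$ and $\mathsf e\le C(E^{1/2}+\D^{1/2})$, and $H$ and $g$ vanish at $t=0$. Lemma \ref{l:energy} and Young's inequality yield $E(t)\le C\int_0^tE$. Hence $V=0$ and $\xi=0$, and then $\pi=0$ by \eqref{press}. \qed

\section{Concluding remarks}

First, for motions starting from rest the proof justifies the whole series of Lemma \ref{l:series}, and not only its first term. Indeed, $\kappa_0$ and $L$ may be taken arbitrarily large, and by uniqueness the solution does not depend on them.

Second, the size of $\mathcal O$ is restricted in order to keep the skeleton stable and the map $\eta$ nondegenerate. Some restriction on the strain is to be expected, because a periodic skeleton under compression may buckle on the scale of a few cells \cite{GMT}. We have not tried to reach the buckling threshold.

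Third, the results concern a periodic microstructure on the torus, and data which are either at rest or adapted to the expansion. Outer boundaries, random pores, and data which excite elastic waves of speed $1/\e$ are not covered. Nor do we prove that the pore-scale solution in Theorem \ref{main2}(ii) exists for all time at fixed $\e$.

\end{document}
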